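# Uniqueness for compressible flows with merely bounded density: Yudovich's theorem for general kernels, and the 3D Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\partial_t\rho+(K*\rho)\cdot\nabla\rho=0$ is globally well posed in $L^1\cap L^\infty(\mathbb R^n)$ for every $C^2$ kernel homogeneous of degree $1-n$, with no condition on its divergence. We also prove the Danchin–Mucha uniqueness conjecture for the three-dimensional compressible Navier–Stokes equations, for every $C^1$ pressure law. For $P=a\rho^\gamma$ with $\gamma>3/2$, their solutions are unique even among all Lions–Feireisl weak solutions.

## 1. Results

In both problems the velocity gradient contains a singular integral of a function that is only bounded. The flow is therefore neither Lipschitz nor volume preserving.

### 1.1 Nonlinear transport

Let $n\ge2$ and let $K\in C^2(\mathbb R^n\setminus\{0\};\mathbb R^n)$ be homogeneous of degree $1-n$. Consider
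$$\partial_t\rho+v\cdot\nabla\rho=0,\qquad v=K*\rho,\qquad \rho(0)=\rho_0. \tag{1}$$
A weak solution is a distributional solution $\rho\in L^\infty(0,T;L^1\cap L^\infty)$, where $v\cdot\nabla\rho$ means $\operatorname{div}(\rho v)-\rho\operatorname{div}v$.

**Previous results.** Yudovich's theory [Y] covers divergence-free kernels. For general $K$, Cantero [Can] proved well-posedness for Hölder data, as a first step towards the $L^1\cap L^\infty$ problem. For odd $K$, Cantero, Mateu, Orobitg and Verdera [CMOV] constructed $C^{1,\gamma}$ patch solutions, unique among such patches. For the planar Cauchy kernels $e^{i\theta}/(2\pi z)$ and bounded, compactly supported data, existence is due to Clop and Sengupta [CS], and uniqueness was recently proved in [CCF]. Both proofs use the quasiconformality of the flow, which fails for general kernels.

**Theorem A.** *For every such $K$, every $\rho_0\in L^1\cap L^\infty(\mathbb R^n)$ and every $T>0$, problem (1) has exactly one weak solution. On bounded subsets of $L^1\cap L^\infty$, the solution map is continuous from $L^2$ to $C([0,T];L^2)$.*

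*If two solutions are bounded by $M$ in $L^1\cap L^\infty$ and their data are at $L^2$ distance $\delta<1$, then their flows satisfy*
$$\|\nabla(X_2\circ X_1^{-1})(t)-\mathrm{Id}\|_2^2\le C\delta^{1-Ct},\qquad 0\le t\le\tau, \tag{2}$$
*where $C$ and $\tau\in(0,1/(2C)]$ depend only on $K$ and $M$.*

In particular, the patches of [CMOV] are unique among all weak solutions.

### 1.2 Compressible Navier–Stokes

On $\mathbb T^3$ consider
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P(\rho)=\mathcal Lu. \tag{3}$$
Here $\mathcal L=\mu\Delta+(\nu-\mu)\nabla\operatorname{div}$ with $\mu,\nu>0$, and $P\in C^1[0,\infty)$ with $P(0)=0$. The data are $(\rho,\rho u)(0)=(\rho_0,\rho_0u_0)$, where $0\le\rho_0\in L^\infty$, $\int\rho_0>0$ and $u_0\in H^1$. Put
$$\mathcal D(u,w)=-\langle\mathcal Lu,w\rangle,\qquad H(\xi)=\xi\int_1^\xi P(s)s^{-2}ds .$$

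A *finite-energy weak solution* is a distributional solution with the following properties.

- $0\le\rho\in C([0,T];L^1)$, $u\in L^2H^1$, and $\rho|u|^2,P(\rho),H(\rho)\in L^\infty L^1$.
- For every compactly supported $\beta\in C^1[0,\infty)$,
$$\partial_t\beta(\rho)+\operatorname{div}(\beta(\rho)u)=(\beta(\rho)-\rho\beta'(\rho))\operatorname{div}u. \tag{4}$$
- For a.e. $t$, $\ \int(\frac12\rho|u|^2+H(\rho))(t)+\int_0^t\mathcal D(u,u)\le\int(\frac12\rho_0|u_0|^2+H(\rho_0))$.

For $P=a\rho^\gamma$ with $\gamma>3/2$, such solutions exist globally [L, FNP].

A *Hoff solution* (compare [H1]) is a finite-energy weak solution $(r,U)$ such that, with $\dot U=\partial_tU+U\cdot\nabla U$,
$$r\in L^\infty L^\infty,\qquad U\in L^\infty H^1,\qquad \sqrt r\,\dot U,\ \sqrt t\,\nabla\dot U\in L^2L^2 .$$
Vacuum is allowed, and no regularity of $r$ is assumed.

**Previous results.** Weak–strong uniqueness [G, FJN, F] requires a regular density for the strong solution. For discontinuous densities in 3D, uniqueness was known for linear pressure [H2, DM] or under striated regularity [DFP, LZ].

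Danchin and Mucha [DM, Theorems 1.1 and C.1] constructed global Hoff solutions for large $\nu$, on $\mathbb T^2$ and, under a smallness condition, on $\mathbb T^3$. They conjectured uniqueness in both dimensions for increasing convex pressures. Pescatore and Violini [PV] recently proved the 2D case for $C^1$ pressures. Their competing solution must have bounded density, satisfy $\operatorname{div}u\in L^1L^\infty$, and obey the energy equality.

**Theorem B.** *Let $(r,U)$ be a Hoff solution and $(\rho,u)$ a finite-energy weak solution of (3) on $[0,T]\times\mathbb T^3$, with the same data. Assume one of the following.*

*(a) $\rho$ is bounded.*

*(b) $P\in C^2(0,\infty)$, $\xi^2P''(\xi)$ is bounded near $0$, and $C^{-1}\xi^\gamma\le P(\xi)\le C\xi^\gamma$ for large $\xi$, with $\gamma>3/2$.*

*Then $(\rho,u)=(r,U)$.*

The pressure need not be monotone. Part (a) proves the conjecture in 3D for all $C^1$ pressures. It also contains the theorem of [PV], by adding a dummy variable. Part (b) assumes nothing extra about the weak solution, and gives:

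**Corollary.** *Let $P=a\rho^\gamma$ with $\gamma>3/2$. Under the hypotheses of [DM, Theorem C.1], the Lions–Feireisl weak solution is unique for all time.*

### 1.3 Methods

From [CCF] we take the idea of comparing derivatives of the flows. We replace quasiconformality by a Lipschitz truncation [AF] of the relative flow and an endpoint commutator estimate.

Theorem B uses the effective flux [H1, L], the effective velocity [Ha], and a splitting of the pressure law similar to that in [F]. Separating a pressure difference into displacement and compression is an idea of [PV]. We obtain such a separation by duality in the variables $(x,\rho)$, which needs no flow for the weak solution.

Throughout, $\eta_\varepsilon$ is a standard mollifier. Sections 2 and 3 are independent.

## 2. Proof of Theorem A

Write $\mathcal Tf=\nabla(K*f)$. Each entry of $\mathcal T$ is a multiple of the identity plus a principal value operator. The kernel of the latter is $C^1$, homogeneous of degree $-n$, and has mean zero on the sphere. We use three classical facts.

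**(F1)** $\|\mathcal Tf\|_p\le Cp\|f\|_p$ for $2\le p<\infty$. Also $K*f$ is bounded and log-Lipschitz, with norm at most $C\|f\|_{L^1\cap L^\infty}$, and it vanishes at infinity.

**(F2)** (Calderón [Cal].) For Lipschitz $b$, $g\in C_c^\infty$ and $1<p<\infty$,
$$\|b\,\mathcal T\partial_jg-\mathcal T(b\,\partial_jg)\|_p\le C_p\|\nabla b\|_\infty\|g\|_p .$$

**(F3)** Let $\mathcal M$ be the maximal operator. A bounded Lipschitz map $b$ agrees outside $\{\mathcal M\nabla b>s\}$ with a bounded $Cs$-Lipschitz map.

### 2.1 Singular integrals under a change of variables

**Lemma 1.** *Let $\Psi=\mathrm{id}+\psi$, where $\psi$ is bounded and $\frac12$-Lipschitz, with $\nabla\psi\in L^2$. For $g\in L^2\cap L^\infty$,*
$$\|(\mathcal Tg)\circ\Psi-\mathcal T(g\circ\Psi)\|_2\le C\|g\|_\infty\|\nabla\psi\|_2 .$$

*Proof.* We treat one entry of $\mathcal T$. By approximation we may assume that $\psi$ is smooth, $g\in C_c^\infty$ and $|g|\le1$. Put $\mathcal C(b,g)=b\cdot\nabla\mathcal Tg-\mathcal T\operatorname{div}(bg)$. We claim that for bounded Lipschitz fields $b$ with $\nabla b\in L^2$,
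$$\|\mathcal C(b,g)\|_2\le C\|\nabla b\|_2. \tag{5}$$

First let $b$ be $1$-Lipschitz and supported in a cube $Q$ of side $l$ and centre $x_Q$. Then $|b|\le Cl$. Outside $2Q$, the kernel bound gives $|\mathcal C(b,g)|\le Cl^{n+1}|x-x_Q|^{-n-1}$. Use a smooth cutoff to write $g=g_1+g_2$, with $g_1$ supported in $4Q$ and $g_2=0$ on $3Q$. By (F1) and (F2), $\|\mathcal C(b,g_1)\|_4\le C|Q|^{1/4}$. Also $|\mathcal C(b,g_2)|=|b\cdot\nabla\mathcal Tg_2|\le C$. Hence, for $h\in C_c^\infty$,
$$\Big|\int\mathcal C(b,g)h\Big|\le C\int_Qh^*,\qquad h^*=(\mathcal M|h|^{4/3})^{3/4}. \tag{6}$$

For general $b$, let $\Omega_k=\{\mathcal M\nabla b>2^k\}$, and let $b_k$ be given by (F3) with $s=2^k$. Then $b_k=b$ for large $k$. By (F2), $\mathcal C(b_k,g)\to0$ in $L^2$ as $k\to-\infty$.

The map $b_{k+1}-b_k$ is $C2^k$-Lipschitz and vanishes outside $\Omega_k$. A Whitney partition of unity splits it into $C2^k$-Lipschitz pieces, supported in cubes $Q\subset\Omega_k$ of bounded overlap. We may sum (6) over these pieces, because $\int\mathcal C(b,g)h$ is the pairing of $b$ with a fixed $L^1$ function. This gives
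$$\Big|\int\mathcal C(b,g)h\Big|\le C\sum_k2^k\int_{\Omega_k}h^*\le C\int(\mathcal M\nabla b)\,h^*\le C\|\nabla b\|_2\|h\|_2 ,$$
which proves (5).

Now set $\Psi_s=\mathrm{id}+s\psi$, $b_s=\psi\circ\Psi_s^{-1}$ and $g_s=g\circ\Psi\circ\Psi_s^{-1}$. Then $\partial_sg_s=-b_s\cdot\nabla g_s$, so
$$\partial_s\big[(\mathcal Tg_s)\circ\Psi_s\big]=\big[\mathcal C(b_s,g_s)+\mathcal T(g_s\operatorname{div}b_s)\big]\circ\Psi_s .$$
The maps $\Psi_s$ are uniformly bi-Lipschitz. Apply (5) and integrate over $s\in[0,1]$. ∎

### 2.2 Stability of approximate solutions

Call $\sigma$ *admissible* if $\|\sigma(t)\|_1+\|\sigma(t)\|_\infty\le M$ and $\sigma\in L^\infty H^j$ for all $j$. Constants below depend only on $K$ and $M$. For $v=K*\sigma$, (F1) and Chebyshev's inequality with $p$ proportional to $\lambda$ give
$$\int_{\{|\nabla v|>\lambda\}}|\nabla v|^2dx\le Ce^{-c\lambda},\qquad\lambda\ge1. \tag{7}$$
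Let $\sigma_1,\sigma_2$ be admissible, with velocities $v_i$ and flows $X_i$. Put
$$A(a)=\max_{i=1,2}\int_0^\tau|\nabla v_i|(s,X_i(s,a))\,ds .$$
For $t\le\tau$ we have $|(\nabla X_i)^{\pm1}|\le Ce^A$, and $J_i=\det\nabla X_i$ satisfies $J_i^{\pm1}\le e^{nA}$.

**Lemma 2.** *If $\tau=\tau(K,M)$ is small, then $\int_{\{A>1\}}e^{(3n+8)A}\le C$. Moreover, suppose that $0<\delta\le1$, $|h|\le2M$, and $\|h\|_{L^2(\{A\le\lambda\})}\le e^{n\lambda/2}\delta$ for all $\lambda\ge1$. Then*
$$\int h^2e^{nA}\,da\le C\delta. \tag{8}$$

*Proof.* Suppose that $\int_0^t|\nabla v_i|(s,X_i(s,a))ds$ reaches $\lambda\ge1$ at a time $t_a\le\tau$. At least $\lambda/2$ of this integral comes from times at which $|\nabla v_i|>\lambda/(2\tau)$. Also $J_i(s,a)\ge e^{-n\lambda}$ for $s\le t_a$. Integrating in $a$, changing variables and using (7), we get
$$|\{A>\lambda\}|\le Ce^{n\lambda-c\lambda/(2\tau)} .$$
This gives the first claim. Splitting at $A=\lambda$ now bounds the left side of (8) by $e^{2n\lambda}\delta^2+Ce^{-2n\lambda}$. Take $\lambda=1+\frac1{2n}\log\frac1\delta$. ∎

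**Proposition 3.** *Let $R_i=\partial_t\sigma_i+v_i\cdot\nabla\sigma_i$, and suppose that*
$$\|\sigma_1(0)-\sigma_2(0)\|_2+\|R_1\|_{L^1L^2}+\|R_2\|_{L^1L^2}\le\delta,\qquad 0<\delta\le1 .$$
*Then (2) holds.*

*Proof.* Let $\Phi=X_2\circ X_1^{-1}$. Integrating the equations along the flows shows that (8) applies to $h=\sigma_1\circ X_1-\sigma_2\circ X_2$. Hence
$$\|\sigma_1-\sigma_2\circ\Phi\|_2^2\le C\delta. \tag{9}$$
Set $Z=\nabla\Phi-\mathrm{Id}$, $y=\|Z\|_2^2$ and $\Gamma=\max(|\nabla v_1|,|\nabla v_2|\circ\Phi)$. Differentiating $\partial_t\Phi+v_1\cdot\nabla\Phi=v_2\circ\Phi$ gives
$$(\partial_t+v_1\cdot\nabla)Z=(\nabla v_2\circ\Phi-\nabla v_1)+(\nabla v_2\circ\Phi)Z-Z\nabla v_1 .$$
Therefore
$$y'\le C\int\Gamma|Z|^2+2\int|Z|\,|\nabla v_2\circ\Phi-\nabla v_1|. \tag{10}$$

Fix $t$ and let $B=\{\mathcal MZ>c_0\}$, with $c_0=c_0(n)$ small. Then $|B|\le Cy$. By (F3), $\Phi$ agrees outside $B$ with a map $\Psi=\mathrm{id}+\psi$, where $\psi$ is bounded and $\frac12$-Lipschitz. Since $\nabla\psi=Z$ a.e. outside $B$, we have $\|\nabla\psi\|_2^2\le Cy$. By (9),
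$$\|\sigma_1-\sigma_2\circ\Psi\|_2^2\le C\delta+4M^2|B|\le C(\delta+y).$$
Outside $B$,
$$\nabla v_2\circ\Phi-\nabla v_1=\big[(\mathcal T\sigma_2)\circ\Psi-\mathcal T(\sigma_2\circ\Psi)\big]+\mathcal T(\sigma_2\circ\Psi-\sigma_1).$$
By Lemma 1, the squared $L^2$ norm of the right side is at most $C(y+\delta)$. On $B$, the last integrand in (10) is at most $\Gamma(1+|Z|^2)$. Thus, for $\lambda\ge1$,
$$y'\le C\lambda y+C\delta+C\int_{\{\Gamma>\lambda\}}\Gamma(1+|Z|^2)\,dx .$$

Let $\gamma_i=|\nabla v_i|\mathbf 1_{\{|\nabla v_i|>\lambda\}}$. The last integral is at most $C\sum_i\int(\gamma_i\circ X_i)e^{(n+4)A}da$. Split this at $A=1$, and use Cauchy–Schwarz with weight $J_i$ on $\{A>1\}$. By (7) and Lemma 2 we get the bound
$$C\sum_i\Big[\|\gamma_i\|_1+\|\gamma_i\|_2\Big(\int_{\{A>1\}}e^{(3n+8)A}\Big)^{1/2}\Big]\le Ce^{-c'\lambda}.$$
Take $\lambda=1+\frac1{c'}\log\frac1\delta$. Since $y(0)=0$, Gronwall's lemma gives (2), after decreasing $\tau$ if necessary. ∎

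### 2.3 Conclusion

**Uniqueness.** Let $\rho_1,\rho_2$ be weak solutions, with velocities $v_i$. The functions $\sigma_i=\eta_\varepsilon*\rho_i$ are admissible, with velocities $v_i^\varepsilon=\eta_\varepsilon*v_i$. Their residuals are
$$R_i(x)=\int\rho_i(x')\big(v_i^\varepsilon(x)-v_i(x')\big)\cdot\nabla\eta_\varepsilon(x-x')\,dx'+\eta_\varepsilon*(\rho_i\operatorname{div}v_i)(x).$$
As in [DL], $\|R_i\|_2\le C\|\nabla v_i\|_4\|\rho_i\|_4$. With $v_i$ fixed, this expression tends to $0$ in $L^2$ when $\rho_i$ is replaced by a test function. By density and dominated convergence, $R_i\to0$ in $L^1L^2$.

The fields $v_i$ are log-Lipschitz, so the flows of $v_i^\varepsilon$ and their inverses converge uniformly to $X_i^{\pm1}$. Proposition 3 and lower semicontinuity give (2).

If the data agree, then $X_2\circ X_1^{-1}$ is a translation for $t\le\tau$. By (F1), $X_i(t,a)-a\to0$ as $|a|\to\infty$, so $X_1=X_2$. Take $f\in C_c$ with $|f|\le M$ and $\|f-\rho_0\|_2<1$. Apply (8) to $\sigma_i\circ X_i^\varepsilon-f$ and let $\varepsilon\to0$. This gives
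$$\|\rho_i(t)-f\circ X_i(t)^{-1}\|_2^2\le C\|\rho_0-f\|_2 .$$
Letting $f\to\rho_0$ shows that $\rho_1=\rho_2$ on $[0,\tau]$. Iteration covers $[0,T]$.

**Existence and continuity.** Let $\rho_0^k\to\rho_0$ in $L^2$, boundedly in $L^1\cap L^\infty$, and let $\varepsilon_k\to0$. Put $\rho^k(t)=\rho_0^k$ for $t\le0$. On successive intervals of length $\varepsilon_k$, solve the linear transport equation with the spatially smooth velocity
$$v^k(t)=K*\eta_{\varepsilon_k}*\rho^k(t-\varepsilon_k).$$
The $L^\infty$ norm is conserved. The $L^2$ boundedness of $\mathcal T$ gives
$$\frac d{dt}\|\rho^k\|_1=\int|\rho^k|\operatorname{div}v^k\le C\|\rho_0^k\|_\infty\sup_{s\le t}\|\rho^k(s)\|_1 .$$
So a single bound $M$ holds on $[0,T]$ for all $k$.

For $f$ as above and large $k$, (8) gives $\|\rho^k-f\circ(X^k)^{-1}\|_2^2\le C\|\rho_0^k-f\|_2$ on $[0,\tau]$. By (F1), the functions $f\circ(X^k)^{-1}$ are equicontinuous and have uniformly bounded supports. Hence $(\rho^k)$ is precompact in $C([0,\tau];L^2)$, and by iteration in $C([0,T];L^2)$.

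Along a convergent subsequence, $v^k$ converges uniformly and $\nabla v^k$ converges in $L^2$. The limit is therefore a weak solution, and by uniqueness the whole sequence converges. The sequences $\rho_0^k$ and $\varepsilon_k$ were arbitrary, so a diagonal argument gives continuity of the solution map. ∎

## 3. Proof of Theorem B

We prove uniqueness on a short interval and extend it in §3.6. So assume $T\le1$. Let $\varepsilon>0$ be small and put $\lambda=\log(1/\varepsilon)\ge2$. Constants may depend on the two solutions, but not on $\varepsilon$.

Write $\|\cdot\|_*$ for the norm of $W^{-1,6}=(W^{1,6/5})^*$. By Sobolev embedding, $\|f\|_*\le C\|f\|_2$.

### 3.1 Preliminaries

Let $r^*=\max(1,\|r\|_{L^\infty L^\infty})$ and fix $k\ge4r^*$. In case (a), take $k\ge\sup\rho$ and set $\gamma=2$. In case (b), take $k$ so large that the growth bounds hold on $[k,\infty)$. In both cases $\rho\in L^\infty L^\gamma$, and
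$$q:=2\gamma/(\gamma-1)<6 .$$
Choose a smooth function $0\le\chi\le1$ that vanishes on $[0,k]$ and equals $1$ on $[2k,\infty)$. Put
$$\Pi=(1-\chi)P,\quad P_\infty=\chi P,\quad H_\infty(\xi)=\xi\int_1^\xi P_\infty(s)s^{-2}ds,\quad\beta_0(\xi)=(1-\chi(\xi))\xi .$$

Let $\mathcal A=\nu^{-1}\nabla\Delta^{-1}$, acting as zero on constants, and let $\bar f$ denote the mean of $f$. Then $\mathcal L\mathcal Af=\nabla f$, $\ \nu\operatorname{div}\mathcal Af=f-\bar f$, and $\|\mathcal Af\|_6\le C\|f\|_*$. Define
$$W=U-\mathcal AP(r),\qquad G=\nu\operatorname{div}U-P(r).$$
We have $\partial_tU\in L^2_{\rm loc}((0,T];L^{3/2})$. So $U$ is weakly continuous in $H^1$ for $t>0$, and the momentum equation becomes $\mathcal LW=r\dot U$. Set
$$\kappa_0=1+\|r\dot U\|_2,\qquad\kappa=1+\|r\dot U\|_4,\qquad\kappa_1=1+\|\dot U\|_{H^1}.$$
Then $\kappa_0\le C\kappa\le C\kappa_1$. The Poincaré inequality with weight $r$ and the interpolation $\kappa\le C\kappa_0^{1/4}\kappa_1^{3/4}$ show that
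$$\kappa_0^2,\quad\kappa,\quad t\kappa_1^2\ \in L^1(0,T).$$
Elliptic regularity gives
$$\begin{gathered}\|W\|_{H^2}+\|G\|_{H^1}+\|\nabla U\|_6\le C\kappa_0,\qquad\|\nabla U\|_p\le C(\kappa+p)\quad(2\le p<\infty),\\ \|\nabla W\|_\infty+\|G\|_{W^{1,4}}+\|G\|_\infty+\|\operatorname{div}U\|_\infty+\|\nabla U\|_4^2\le C\kappa .\end{gathered}\tag{11}$$
For the last term we used $\|\nabla W\|_4^2\le\|\nabla W\|_2\|\nabla W\|_\infty$.

We also need a commutator bound. Let $b$ be any spatial mollification of $U$, let $z=\mathcal A\pi$, and let $\mathbb Q=\nabla\Delta^{-1}\operatorname{div}$. The field $z$ is a gradient, and $\operatorname{div}(b\cdot\nabla z-b\operatorname{div}z)$ is symmetric in $b$ and $z$. Hence
$$b\cdot\nabla z-\mathcal A\operatorname{div}(b\pi)=-(1-\mathbb Q)\sum_jz_j\nabla b_j+\mathbb Q(z\cdot\nabla b-z\operatorname{div}b)-\nu^{-1}\bar\pi\,\mathbb Qb .$$
Since $q<6$, (11) yields
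$$\|\partial_tz+b\cdot\nabla z\|_q\le C\|\partial_t\pi+\operatorname{div}(b\pi)\|_*+C\kappa\|\pi\|_*. \tag{12}$$

### 3.2 Comparing nonlinear functions of the densities

From now on $b=\eta_\varepsilon*U$ and $G_\varepsilon=\eta_\varepsilon*G$. Taking $p=\lambda$ in (11) gives $\|\nabla b\|_\infty\le C_0(\kappa+\lambda)$. Define
$$\zeta=\operatorname{div}u-\nu^{-1}(\Pi(\rho)+G),\qquad d=\|u-U\|_6+\|\zeta\|_2+\varepsilon\kappa_0,$$
$$I(t)=\int_0^te^{C_0\lambda(t-s)}d(s)\,ds .$$
Note that $d\in L^2(0,T)$, and that $\|U-b\|_6+\|G-G_\varepsilon\|_2\le C\varepsilon\kappa_0$.

**Lemma 4.** *Let $\beta\in C^1[0,\infty)$ have compact support. Then $\beta(\rho)-\beta(r)=\pi_\beta+j_\beta$, where $\pi_\beta$ has mean zero and*
$$\|\pi_\beta\|_*+\|j_\beta\|_2\le CI,\qquad\|\partial_t\pi_\beta+\operatorname{div}(b\pi_\beta)\|_*\le C(d+\kappa I).$$
*In particular,*
$$\|\beta(\rho)-\beta(r)\|_*\le CI. \tag{13}$$
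*The constants depend on $\beta$ only through $\sup(|\beta|+|\xi\beta'|)$.*

*Proof.* Let $X=X(t;s,x)$ be the flow of $b$ starting from $x$ at time $s$. By (11), its Jacobian is bounded above and below. Put $h(t,x,\xi)=\nu^{-1}(\Pi(\xi)+G_\varepsilon(t,x))$. For $\xi\ge0$ define $\Theta$ and $B$ by
$$\partial_t\Theta=h(t,X,\xi e^{-\Theta}),\qquad\Theta|_{t=s}=0,\qquad B(t;s,x,\xi)=e^\Theta\beta(\xi e^{-\Theta}).$$
The functions $\Pi$ and $\xi\Pi'$ are bounded. Differentiating the ODE therefore gives
$$|\Theta|+|\xi\partial_\xi\Theta|\le C,\qquad|\nabla_x\Theta|\le C\int_s^t|\nabla G_\varepsilon(t',X)|\,|\nabla X|\,dt' .$$
Consequently
$$\begin{gathered}|B|+|\xi\partial_\xi B|\le C,\qquad|\partial_tB|\le C\kappa(t),\\ \|\nabla X\|_\infty+\big\|\sup_\xi|\nabla_xB|\big\|_3\le Ce^{C_0\lambda(t-s)}.\end{gathered} \tag{14}$$

Fix $t$ and a smooth function $\varphi$. The function $\phi(s,x,\xi)=\varphi(X)B$ solves
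$$\partial_s\phi+b\cdot\nabla_x\phi+(\phi-\xi\partial_\xi\phi)h=0,\qquad\phi|_{s=t}=\varphi(x)\beta(\xi).$$
It is $C^1$ for $s>0$, with bounded derivatives and compact support in $\xi$. By approximation with sums of products, (4) extends to such functions. It gives
$$\frac d{ds}\int\phi(s,x,\rho)\,dx=\int\Big[(u-b)\cdot\nabla_x\phi+(\phi-\xi\partial_\xi\phi)(\operatorname{div}u-h)\Big]_{\xi=\rho}dx .$$
The same identity holds for $(r,U)$. In these identities,
$$\operatorname{div}u-h|_{\xi=\rho}=\zeta+\nu^{-1}(G-G_\varepsilon),\qquad\operatorname{div}U-h|_{\xi=r}=\nu^{-1}(G-G_\varepsilon).$$
Subtract the two identities and integrate over $(0,t)$. The initial terms cancel. We define $\pi_\beta$ by the terms in which $\varphi$ is differentiated:
$$\langle\pi_\beta(t),\varphi\rangle=\int_0^t\!\!\int\mathbf J\cdot\nabla_x[\varphi(X)]\,dx\,ds,\qquad\mathbf J=(u-b)B|_{\xi=\rho}-(U-b)B|_{\xi=r}.$$
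Here $u,U,b,\rho,r$ are evaluated at $(s,x)$. By (14), this expression is bounded by $CI\|\nabla\varphi\|_{6/5}$. The remaining terms define $j_\beta$. They are bounded by $CI\|\varphi\|_2$, since $\frac16+\frac13+\frac12=1$.

Finally, differentiation in $t$ gives
$$\frac d{dt}\langle\pi_\beta,\varphi\rangle-\langle\pi_\beta,b\cdot\nabla\varphi\rangle=\int\mathbf J|_{s=t}\cdot\nabla\varphi+\int_0^t\!\!\int\partial_t\mathbf J\cdot\nabla_x[\varphi(X)] .$$
By (14), the right side is bounded by $C(d+\kappa I)\|\nabla\varphi\|_{6/5}$. ∎

Approximating by $\beta(\cdot+1/j)$, we see that (4) and (13) also hold for compactly supported $\beta\in C[0,\infty)\cap C^1(0,\infty)$ with $\xi\beta'$ bounded. Here $\xi\beta'$ is given the value $0$ at $\xi=0$.

### 3.3 Relative energy

A *comparison field* is a field $V\in L^\infty H^1$ with $\|V(t)-U(t)\|_q\to0$ as $t\to0$, and with the following regularity on each $[s,T]$, $s>0$.

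- In case (a): $\partial_tV\in L^2L^{3/2}$.
- In case (b): $\partial_tV\in L^2L^6$, $\operatorname{div}V$ is bounded, and $\nabla V\in L^\infty L^p$ for all $p<\infty$.

Put $w=u-V$ and $E=\int(\frac12\rho|w|^2+H_\infty(\rho))\ge0$. We claim that, for a.e. $t$,
$$E(t)+\int_0^t\mathcal D(w,w)\le\int_0^t\mathcal R, \tag{15}$$
provided $\mathcal R\in L^1(0,T)$, where
$$\begin{aligned}\mathcal R={}&\mathcal D(W+\mathcal A\Pi(\rho)-V,\,w)\\&+\int\big(r\dot U-\rho(\partial_tV+u\cdot\nabla V)\big)\cdot w-\int P_\infty(\rho)\operatorname{div}V.\end{aligned} \tag{16}$$

To prove this, note that $H-H_\infty$ is linear for large $\xi$. So (4) and conservation of mass give $\frac d{dt}\int(H-H_\infty)(\rho)=-\int\Pi(\rho)\operatorname{div}u$. After mollification, the regularity of $V$ allows us to test (3) with $\frac12|V|^2$ and $V$ on $[s,t]$:
$$\frac d{dt}\int\tfrac12\rho|V|^2=\int\rho V\cdot(\partial_tV+u\cdot\nabla V),$$
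$$\frac d{dt}\int\rho u\cdot V=\int\big[\rho u\cdot(\partial_tV+u\cdot\nabla V)+P(\rho)\operatorname{div}V\big]-\mathcal D(u,V).$$
Combine these three identities with the energy inequality, using $\mathcal D(W,w)=-\int r\dot U\cdot w$ and $\mathcal D(\mathcal Af,w)=\int f\operatorname{div}w$.

It remains to let $s\to0$. Along a sequence, $U(s)$ and $V(s)$ converge in $L^q$ to some $U_*$, with $\rho_0U_*=\rho_0u_0$. Also $\rho u(s)\rightharpoonup\rho_0u_0$ in $L^{q'}$ and $\rho(s)\rightharpoonup\rho_0$ in $L^\gamma$. Hence $\int\rho u\cdot V(s)$ and $\int\rho|V|^2(s)$ both tend to $\int\rho_0|u_0|^2$. The initial terms cancel, and (15) follows.

Set
$$S=E+I^2/t+\varepsilon^2 .$$

**Lemma 5.** *Suppose that for each small $\varepsilon$ there is a comparison field such that*
$$d\le C(\|w\|_{H^1}+I+\varepsilon\kappa_0) \tag{17}$$
*and, for every $\delta>0$,*
$$|\mathcal R|\le\delta\|w\|_{H^1}^2+C_\delta f(t)\,(S+\varepsilon^{-3}S^3), \tag{18}$$
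*with $f\in L^1(0,T)$ independent of $\varepsilon$. Then $(\rho,u)=(r,U)$ on some interval $[0,\tau]$, $\tau>0$.*

*Proof.* For fixed $\varepsilon$ the function $S$ is bounded. So $\mathcal R\in L^1$, and (15) holds.

By (17), $I'\le C_1\lambda I+C(\|w\|_{H^1}+\varepsilon\kappa_0)$. Gronwall's lemma and Cauchy–Schwarz give
$$I^2\le Ct\,\Sigma,\qquad\Sigma(t):=\int_0^te^{2C_1\lambda(t-s)}\big(\|w\|_{H^1}^2+\varepsilon^2\kappa_0^2\big)ds .$$
Since $\rho$ has fixed positive mass and is bounded in $L^{6/5}$, we have $|\bar w|\le C(E^{1/2}+\|\nabla w\|_2)$. Hence $\mathcal D(w,w)\ge2c\|w\|_{H^1}^2-CE$ for some $c>0$. Define
$$Y(t)=\int_0^t(\mathcal R-\mathcal D(w,w))+c\,\Sigma(t)+\varepsilon^2 .$$
By (15), $S+\Sigma\le CY$. Using (18) with $\delta=c$ gives
$$Y'\le C(\lambda+f+\kappa_0^2)Y+Cf\varepsilon^{-3}Y^3,\qquad Y(0)=\varepsilon^2 .$$
As long as $Y\le\varepsilon^{3/2}$, it follows that $Y\le C\varepsilon^{2-C_2t}$. Let $\tau=\min(T,1/(4C_2))$. For small $\varepsilon$, a continuity argument gives $Y\le C\varepsilon^{7/4}$ on $[0,\tau]$.

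Thus $I\to0$ as $\varepsilon\to0$. This gives $u=U$. By (13), it also gives $\beta(\rho)=\beta(r)$ for every $\beta$, so $\rho=r$. ∎

### 3.4 Case (a)

Here $P_\infty(\rho)=0$. Take
$$z=\mathcal A\pi_\Pi,\qquad V=U+z=W+\mathcal A\Pi(\rho)-\mathcal Aj_\Pi .$$
By Lemma 4, $\|z\|_6\le CI$ and $\|\nabla z\|_2\le C(1+I)$. Together with (12), this shows that $V$ is a comparison field. We have $u-U=w+z$ and $\zeta=\operatorname{div}w-\nu^{-1}j_\Pi$, so (17) holds.

Write $\partial_tV+u\cdot\nabla V=\dot U+F$, where
$$F=(\partial_tz+b\cdot\nabla z)+(u-b)\cdot\nabla z+(u-U)\cdot\nabla U .$$
By (12) and Lemma 4, $\|F\|_{3/2}\le C(1+I)d+C\kappa I$. Since $\rho$ is bounded, $\|\rho w\|_3\le CE^{1/4}\|w\|_{H^1}^{1/2}$.

Next, (13) and $\|\dot U\cdot w\|_{W^{1,6/5}}\le C\kappa_1\|w\|_{H^1}$ give
$$\Big|\int(\beta_0(r)-\beta_0(\rho))\dot U\cdot w\Big|\le C\kappa_1I\|w\|_{H^1}\le\delta\|w\|_{H^1}^2+C_\delta\,t\kappa_1^2S. \tag{19}$$
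This estimate holds in both cases. In the present case, $\beta_0(r)-\beta_0(\rho)=r-\rho$.

The remaining terms of (16) are bounded by
$$CI\|w\|_{H^1}+CE^{1/4}\|w\|_{H^1}^{1/2}\big((1+I)d+\kappa I\big).$$
By (17) and Young's inequality, this is at most
$$\delta\|w\|_{H^1}^2+C_\delta\big((1+I)^4E+\kappa^2I^2+\varepsilon^2\kappa_0^2\big).$$
So (18) holds with $f=\kappa_0^2+t\kappa_1^2$, and Lemma 5 applies.

### 3.5 Case (b)

**Step 1: the region of high density.** Let
$$\varrho(t)=r^*\exp\int_0^t\nu^{-1}(\|G\|_\infty+\|\Pi\|_\infty),$$
and decrease $T$ so that $\varrho\le2r^*$. The function $\psi(y)=(\sqrt y-1)_+^2$ satisfies $y\psi'=\psi+\sqrt\psi$. Both $\psi-y$ and $y(\psi'-1)$ are $O(1+\sqrt y)$. By truncation and conservation of mass, we may therefore use $\psi(\rho/\varrho)$ in (4). Since $\operatorname{div}u+\varrho'/\varrho\ge\zeta$,
$$\frac d{dt}\int\psi(\rho/\varrho)=-\int\sqrt\psi\,\Big(\operatorname{div}u+\frac{\varrho'}\varrho\Big)-\frac{\varrho'}\varrho\int\psi\ \le\ \|\zeta\|_2\Big(\int\psi\Big)^{1/2}.$$
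The integral vanishes initially, and $k\ge2\varrho$. Hence
$$\int_{\{\rho>k\}}\rho\le CI^2\le CtS .$$
Since $H_\infty(\xi)\ge c\xi^\gamma$ for $\xi\ge4k$, we also have $\int_{\{\rho>k\}}\rho^\gamma\le CS$.

Put $\theta=(\gamma-\frac65)/(\gamma-1)$. The condition $\gamma>\frac32$ says exactly that $\theta>\frac35$. Define $\alpha>0$ by $\frac53\theta=1+2\alpha$. Hölder's inequality gives $\int_{\{\rho>k\}}\rho^{6/5}\le Ct^\theta S$. Thus
$$\int P_\infty(\rho)\le CS,\qquad\|\rho\mathbf 1_{\{\rho>k\}}\|_{6/5}^2\le Ct^{1+2\alpha}S^{5/3}. \tag{20}$$

**Step 2: the comparison field.** Let $\ell=\varepsilon t^\alpha$, and let a subscript $\ell$ denote convolution with $\eta_\ell$. Put $g=\kappa_1+1/t$. Then $t^\alpha g$ and $t^{1+\alpha}g^2$ are integrable. Take
$$\pi=\Pi(\rho)-\Pi(r)_\ell,\qquad z=\mathcal A\pi,\qquad V=U_\ell+z=W_\ell+\mathcal A\Pi(\rho).$$
By (13), $\|z\|_6+\|\pi\|_*\le C(I+\ell)$. Also $\nu\operatorname{div}V=G_\ell+\Pi(\rho)-\bar\pi$, so $\|\operatorname{div}V\|_\infty\le C\kappa$. Equation (4) gives $\partial_t\mathcal A\Pi(\rho)\in L^2L^6$, and it follows that $V$ is a comparison field. The identities
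$$u-U=w+z+(U_\ell-U),\qquad\zeta=\operatorname{div}w+\nu^{-1}(G_\ell-G-\bar\pi)$$
give (17).

By (11) and (20), the first and last terms of (16) are bounded by $C\varepsilon\kappa_0\|w\|_{H^1}+C\kappa S$. For the middle term, write
$$\partial_tV+u\cdot\nabla V=A+w\cdot\nabla W_\ell+F,$$
where
$$A=\partial_t(U_\ell)+U_\ell\cdot\nabla U_\ell,\qquad F=(\partial_tz+U_\ell\cdot\nabla z)+z\cdot\nabla V+w\cdot\nabla\mathcal A\Pi(\rho).$$
The term $w\cdot\nabla W_\ell$ contributes at most $C\kappa E$. To estimate $F$ and $A$ we use
$$\partial_t(\varphi_\ell)=(\partial_t\varphi)_\ell+\frac\alpha t\,\varphi*\tilde\eta_\ell,\qquad\tilde\eta=-\operatorname{div}(x\eta).$$

**Step 3: the term $F$.** Let $\Pi_1=\Pi-\xi\Pi'$. By (4),
$$\begin{aligned}\partial_t\pi+\operatorname{div}(U_\ell\pi)={}&\operatorname{div}\big[\Pi(\rho)(U_\ell-u)+(\Pi(r)U)_\ell-\Pi(r)_\ell U_\ell\big]\\&+\Pi_1(\rho)\operatorname{div}u-(\Pi_1(r)\operatorname{div}U)_\ell-\frac\alpha t\,\Pi(r)*\tilde\eta_\ell .\end{aligned}$$
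The bracket has $L^6$ norm at most $C(\|u-U\|_6+\ell\|\nabla U\|_6)\le Cd$. We also have
$$\|\varphi-\varphi_\ell\|_*+\|\varphi*\tilde\eta_\ell\|_*\le C\ell\|\varphi\|_6 .$$
So, up to an error of size $C\ell g$ in $\|\cdot\|_*$, the second line equals
$$\begin{aligned}\Pi_1(\rho)\operatorname{div}u-\Pi_1(r)\operatorname{div}U={}&\Pi_1(\rho)\zeta+\nu^{-1}\big[(\Pi\Pi_1)(\rho)-(\Pi\Pi_1)(r)\big]\\&+\nu^{-1}G\big[\Pi_1(\rho)-\Pi_1(r)\big].\end{aligned}$$
The function $\xi\Pi_1'=-\xi^2\Pi''$ is bounded, so (13) applies to $\Pi_1$ and $\Pi\Pi_1$. Multiplication by $G$ has norm at most $C\|G\|_{W^{1,4}}$ on $W^{1,6/5}$, and hence on its dual. Therefore
$$\|\partial_t\pi+\operatorname{div}(U_\ell\pi)\|_*\le C(d+\kappa I+\ell g).$$
For every $p<\infty$, $\nabla\mathcal A\Pi(\rho)$ is bounded in $L^p$. Using (12), (17) and $q<6$, we obtain
$$\|F\|_q\le C(\|w\|_{H^1}+\varepsilon\kappa_0+\kappa I+\ell g).$$
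Since $\|\rho w\|_{q'}\le\|\rho\|_\gamma^{1/2}\|\sqrt\rho\,w\|_2\le CE^{1/2}$, it follows that
$$\int\rho|w||F|\le\delta\|w\|_{H^1}^2+C_\delta(\kappa+t^\alpha g)S .$$

**Step 4: the acceleration.** We have $A=(\dot U)_\ell+\frac\alpha tU*\tilde\eta_\ell+N$, where
$$N(x)=\int\eta_\ell(y)\big(U_\ell(x)-U(x-y)\big)\cdot\nabla U(x-y)\,dy .$$
Translation estimates give $\|N\|_2\le C\ell\|\nabla U\|_4^2$. The embedding $W^{1,4}\subset C^{1/4}$ gives $\|N\|_\infty\le C\ell^{1/4-3/4}\|\nabla U\|_4^2$. For $\varphi\in H^1$,
$$\|\varphi_\ell-\varphi\|_2+\|\varphi*\tilde\eta_\ell\|_2\le C\ell\|\varphi\|_{H^1},\qquad\|\varphi_\ell\|_\infty+\|\varphi*\tilde\eta_\ell\|_\infty\le C\ell^{-1/2}\|\varphi\|_{H^1}.$$
With (11), these estimates yield
$$\|A-\dot U\|_2\le C\ell g,\qquad\|A\|_\infty\le C\ell^{-1/2}g .$$
Now split
$$r\dot U-\rho A=(\beta_0(r)-\beta_0(\rho))\dot U+\beta_0(\rho)(\dot U-A)-\chi(\rho)\rho A,$$
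and pair each term with $w$. The first is bounded by (19). Since $\beta_0(\rho)\le C\sqrt\rho$, the second contributes at most $C\ell gE^{1/2}\le Ct^\alpha gS$. By (20), the third contributes at most
$$C\ell^{-1/2}g\,\|\rho\mathbf 1_{\{\rho>k\}}\|_{6/5}\|w\|_6\le\delta\|w\|_{H^1}^2+C_\delta\,t^{1+\alpha}g^2\,\varepsilon^{-1}S^{5/3}.$$
Finally, $\varepsilon^{-1}S^{5/3}\le S+\varepsilon^{-3}S^3$. So (18) holds with
$$f=\kappa_0^2+\kappa+t\kappa_1^2+t^\alpha g+t^{1+\alpha}g^2\in L^1(0,T),$$
and Lemma 5 applies.

### 3.6 Continuation

A Hoff solution satisfies the energy equality. Indeed, for $t>0$, pair $r\dot U=\mathcal LU-\nabla P(r)$ with $U$ and use (4). The limit at $t=0$ was computed in §3.3.

Suppose the two solutions agree up to a time $t_0$ before the final time. By continuity, they have the same density and momentum at $t_0$. Subtracting the energy equality on $[0,t_0]$ shows that $(\rho,u)$ satisfies the energy inequality starting from $t_0$. Also $(r,U)$ is a Hoff solution starting from $t_0$. The short-time result therefore extends the agreement beyond $t_0$. Hence the solutions agree on the whole interval. ∎
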